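\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\KL}{KL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Hei}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MI}{\mathcal{I}}
\newcommand{\roo}{\varrho}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
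\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Exact overlaps in Carnot groups]{Exact overlaps and the dimension of self-similar sets in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of self-similar measures in Carnot groups without any separation or Diophantine condition. For systems of translations and dilations the dimension is given by a formula involving only the entropies of the induced random walks on the homogeneous quotients of the group. For arbitrary similitudes of a Heisenberg group we reduce it to the dimension of the horizontal projection. In particular, we prove the exact overlaps conjecture for these systems. In the Heisenberg groups it holds up to dimension two, and this bound is sharp.
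\end{abstract}

\maketitle

\section{Introduction}

The simplest sets of fractional dimension are assembled from finitely many smaller copies of themselves. Contracting similitudes $\varphi_i$ of a complete metric space determine a unique nonempty compact set $E=\bigcup_i\varphi_i(E)$. If their ratios are $r_i$, the natural guess for the Hausdorff dimension of $E$ is the \emph{similarity dimension} $\sigma$, defined by $\sum_i r_i^\sigma=1$. In Euclidean spaces P.~A.~P.~Moran \cite{M1946} and J.~E.~Hutchinson \cite{H1981} confirmed the guess under the open set condition, and A.~Schief \cite{S1994} showed that this condition is equivalent to $\HH^\sigma(E)>0$. Z.~Balogh and H.~Rohner \cite{BR2007} carried the equivalence over to doubling metric spaces, and T.~Rajala and M.~Vilppolainen \cite[Theorem 4.9]{RV2011} extended it to properly semiconformal systems.

These results say when the measure vanishes. They do not say when the dimension drops. One obvious cause is an \emph{exact overlap}, that is, two different compositions of the $\varphi_i$ which are the same map. The \emph{exact overlaps conjecture}, going back to K.~Simon \cite{S1996}, asserts that on the line nothing else can force $\dimh E<\min\{1,\sigma\}$. M.~Hochman proved it under exponential separation \cite{H2014} and obtained a version in $\R^d$ \cite{H2015}. Further cases are due to P.~Varj\'u \cite{V2019} and A.~Rapaport \cite{R2022}, among others. The conjecture on the line has now been settled by OpenAI \cite{O2026}; see also S.~Kittle and C.~Kogler \cite{KK2026}. A self-similar measure on $\R$ has dimension $\min\{1,h/\chi\}$, where $h$ is the entropy of the associated random walk and $\chi$ is its Lyapunov exponent. Rapaport \cite{R2026} has since treated diagonal self-affine sets.

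The principal non-Euclidean spaces with a rich supply of similitudes are the Carnot groups. Self-similar sets and Moran constructions are the tool by which Gromov's dimension comparison problem was solved there, see \cite{BT2005,BTW2009} and \cite[Section 5]{RV2011}. Their dimension is known under the open set condition \cite{BR2007,CTU2020}, and, by a theorem of Balogh, J.~Tyson and B.~Warhurst \cite{BTW2009}, for almost every system of translations and dilations with given ratios below $\frac12$. We are not aware of a general result for individual overlapping systems in a non-abelian Carnot group, even under exponential separation.

In this paper we dispense with separation altogether. Consider a system $\varphi_i(y)=a_i\cdot\delta_{r_i}y$ in a Carnot group $\G$, as in \cite{BTW2009}, whose invariant set lies in no coset of a proper homogeneous subgroup. Theorem \ref{thm:formula} states that each of its self-similar measures satisfies
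\begin{equation}\label{eq:intro}
 \dim\mu=\min_N\Big\{\dimh N+\frac{h_N}{\chi}\Big\},
\end{equation}
where $N$ runs over the homogeneous normal subgroups and $h_N$ is the entropy of the random walk induced on $\G/N$. A degenerate system is covered by passing to a subgroup. In the Heisenberg group $\Hei^n$ we allow arbitrary similitudes and obtain in Corollary \ref{cor:heis}
\[
 \dim\mu=\min\{h/\chi,\ 2+\dim\pi\mu\},
\]
where $\pi$ is the projection to $\R^{2n}$. The exact overlaps conjecture follows in Theorem \ref{thm:sets}. For non-degenerate systems it holds as long as $\sigma$ does not exceed the lowest layer occupied by the centre. Thus non-commutativity improves the Euclidean picture: horizontal lines cannot absorb overlaps, and in $\Hei^n$ the threshold is $2$ instead of $1$.

As in Hochman's work, a drop in dimension means that exponentially many compositions are hidden in a single ball of their own size, and the task is to show that they would make $\mu$ larger. The compositions may differ at arbitrarily small scales, and most of their entropy may sit in very unbalanced branchings, so we need estimates that lose only a constant factor. If the compositions differ by central translations, they are sums of independent variables and additive structure gives such an estimate. For $\G=\R$ this is the whole proof, and we claim no originality for that case, which belongs to \cite{O2026,KK2026}. Collecting small contributions from many scales is in the spirit of the variance summation of Kittle and Kogler \cite{KK2024} and of the local entropy averages of Hochman and P.~Shmerkin \cite{HS2012}. In a non-abelian group, however, the coordinates of a composition are not sums of independent variables. The new ingredient is Proposition \ref{prop:noncentral}. A small non-central perturbation moves each point by an almost central element which depends polynomially on the point. We use this dependence as a random code from which the perturbation can be read, even in the presence of an unknown and much larger central translation.

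Section \ref{sec:prelim} fixes the notation and collects the basic facts on entropy. In Section \ref{sec:central} we study how a self-similar measure reacts to random central translations. Section \ref{sec:noncentral} deals with the remaining perturbations. The dimension formulas are proved in Section \ref{sec:dimension}, which ends with the Heisenberg groups and an example showing that the threshold is sharp.

\section{Notation and preliminaries}\label{sec:prelim}

Logarithms are to base $2$. The letters $c$ and $C$ denote positive constants which may change from line to line. They depend only on the group, the system, its probabilities and parameters that have been explicitly fixed. We write $X\asymp Y$ if $cX\le Y\le CX$.

A \emph{graded group} $\G$ is a simply connected Lie group with Lie algebra $V_1\oplus\dots\oplus V_s$, where $[V_i,V_j]\subset V_{i+j}$. It is a \emph{Carnot group} if $V_1$ generates the algebra. We identify $\G$ with its Lie algebra, so that the neutral element is $0$, and fix a Euclidean norm $|\cdot|$ for which the layers are orthogonal. The dilation $\delta_r$ multiplies $V_j$ by $r^j$. We fix a left invariant metric $d$ which induces the usual topology and satisfies $d(\delta_ry,\delta_ry')=r\,d(y,y')$, for instance the Carnot--Carath\'eodory metric. All dimensions refer to $d$. The space $(\G,d)$ is doubling, $\|y\|:=d(0,y)\asymp\max_j|y_j|^{1/j}$, and on bounded sets
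\begin{equation}\label{eq:compare}
 c|y-y'|\le d(y,y')\le C|y-y'|^{1/s}.
\end{equation}

A closed subgroup $N$ is \emph{homogeneous} if it is invariant under dilations. It is then a graded subalgebra, and $\dimh N=\sum_j j\dim(N\cap V_j)$. If $N$ is also normal, $\G/N$ with the quotient metric is a graded group, and $\pi_N$ denotes the projection. The centre $Z$ is homogeneous. For $z\in Z$ the translation $T_z(y)=yz=y+z$ is an isometry which moves every point by $\|z\|$. We write $\nu z$ for the image of a measure $\nu$ under $T_z$. An \emph{axis} is a line through $0$ contained in some $Z\cap V_j$; its Hausdorff dimension is $j$.

By a \emph{similitude} we mean a map $\varphi(y)=a\cdot\Lambda y$, whose \emph{linear part} $\Lambda=\delta_r\Theta$ is a dilation composed with an isometric automorphism $\Theta$ preserving the layers. Such $\Theta$ form a compact group. For the Carnot--Carath\'eodory metric every bijection that multiplies distances by a constant has this form \cite{LO2016}. Note that $\varphi(yu)=\varphi(y)\cdot\Lambda u$. The central translations form a normal subgroup of the similitudes, and $\bar\varphi$ denotes the class of $\varphi$ modulo this subgroup.

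Let $\{\varphi_i\}_{i\in I}$ be a finite system of similitudes with ratios $r_i<1$ and invariant set $E$. For a finite word $\iii$ we use $\varphi_\iii$, $\Lambda_\iii$ and $r_\iii$ for the corresponding composition, its linear part and its ratio. For $t\ge0$, let $\Gamma(t)$ be the set of words $\iii$ with $r_\iii\le2^{-t}$ that have no shorter prefix with this property. Fix positive probabilities $p_i$. A \emph{random word} has independent letters with this distribution. The point $x\in E$ coded by an infinite random word has the \emph{self-similar measure} $\mu$ as its law, and $\mu=\sum_{\iii\in\Gamma(t)}p_\iii\,\varphi_\iii\mu$. Put
\[
 \chi=\sum_{i\in I}p_i\log\frac1{r_i},\qquad h=\lim_{n\to\infty}\frac1nH(\varphi_\iii),
\]
where $\iii$ is a random word of length $n$ and $H$ is Shannon entropy. The limit exists by subadditivity. We use two conditions:
\begin{enumerate}
\item[(A1)] every $\Theta_i$ maps every axis onto itself;
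\item[(A2)] $E$ is not contained in a left coset of a proper homogeneous subgroup.
\end{enumerate}
Condition (A1) is automatic if all $\Theta_i=\id$ or if $\dim Z=1$. It says that $\Theta_i=\pm\id$ on each $Z\cap V_j$. Hence the restriction $\Lambda_\iii|_Z$, which determines $r_\iii$, takes at most $Cn^{\#I}$ values on words of length $n$. In a Carnot group, (A2) means that the projection of $E$ to $V_1$ lies in no affine hyperplane.

\begin{lemma}\label{lem:zariski}
After a conjugation by a left translation, the Zariski closure of $E$ is a homogeneous subgroup which is invariant under every $\varphi_i$. In particular, under \textup{(A2)} no nonzero polynomial vanishes on $E$.
\end{lemma}
\begin{proof}
Let $Y$ be the Zariski closure. The algebraic sets $\varphi_i^k(Y)$ decrease with $k$, so $\varphi_i(Y)=Y$. Conjugate so that $\varphi_1=\delta_r\Theta$. Suppose that a polynomial $f$ vanishes on $Y$, and let $f_b$ be its part of lowest weighted degree $b$. Then $r^{-kb}f\circ\varphi_1^k\to f_b$ along a sequence with $\Theta^k\to\id$, so $f_b$ vanishes on $Y$. It follows that $Y$ is invariant under dilations.

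If $y\mapsto a\cdot\Lambda y$ preserves $Y$, then so does its conjugate $y\mapsto\delta_t(a)\cdot\Lambda y$. Letting $t\to0$ shows that $\Lambda Y=Y$, and hence $aY=Y$. Thus the homogeneous subgroup $\G_0=\{a:aY=Y\}$ is invariant under every $\varphi_i$. Therefore $E\subset\G_0\subset Y$, and $Y=\G_0$ since $\G_0$ is a linear subspace.
\end{proof}

Let $\mathcal P$ be the finite-dimensional space of real polynomials of weighted degree at most $s$. Composition with a similitude is an invertible linear map of $\mathcal P$. The next lemma is a standard decay estimate; compare \cite{KLW2004}.

\begin{lemma}\label{lem:decay}
Under \textup{(A2)} there is $\kappa_0>0$ such that $\mu\{|f|<\eps\|f\|\}\le C\eps^{\kappa_0}$ for all $f\in\mathcal P$ and $\eps>0$, where $\|f\|=\sup_E|f|$ is a norm on $\mathcal P$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:zariski} shows that $\|\cdot\|$ is a norm, so $\|f\circ\varphi_i\|\ge c_0\|f\|$ for some $0<c_0<1$. By equicontinuity there is $b$ such that for every $f\in\mathcal P$ we have $|f|\ge\frac12\|f\|$ on $\varphi_\iii(E)$ for some word $\iii$ of length $b$. Reveal the word coding $x$ in blocks of length $b$, and apply this to $f\circ\varphi_\jjj$, where $\jjj$ is the part revealed so far. We get $\mu\{|f|<\frac12c_0^{kb}\|f\|\}\le(1-\min_ip_i^b)^k$ for all $k$.
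\end{proof}

Next we turn to entropy. Fix nested Borel partitions $\QQ_t$, $t\in\R$, of $\G$ into \emph{cubes} which have diameter at most $C2^{-t}$ and contain a ball of radius $c2^{-t}$, see \cite{KRS2012}. The cube containing $y$ is $\QQ_t(y)$, and we set $\QQ_\infty(y)=y$. Summing over the cubes and using the doubling property gives, for every probability measure $\nu$,
\begin{equation}\label{eq:doubling}
 \int\frac{\nu(B(y,A2^{-t}))}{\nu(\QQ_t(y))}\,d\nu(y)\le C(A),\qquad
 \int\frac{\nu(B(y,Ar))}{\nu(B(y,r))}\,d\nu(y)\le C(A).
\end{equation}
For a measure or a random point, $H_t$ denotes the entropy with respect to $\QQ_t$. The following two facts will be used constantly.
\begin{enumerate}
\item[(E1)] By \eqref{eq:doubling} and Jensen's inequality, $H_t(\nu)=-\int\log\nu(B(y,2^{-t}))\,d\nu(y)+O(1)$. The entropy $H_t$ changes by $O(1)$ if $t$ is changed by $O(1)$ or the points are moved by $O(2^{-t})$. Also $H_{t+\log(1/r)}(\varphi\nu)=H_t(\nu)+O(1)$ for a similitude $\varphi$ of ratio $r$.
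\item[(E2)] The difference $H_{t+L}(\nu)-H_t(\nu)$ is a conditional entropy and hence concave in $\nu$. It is at most $C(L+1)$. It equals $H_{t+L}(\nu)+O(1)$ if $\nu$ is supported in a ball of radius $O(2^{-t})$.
\end{enumerate}

We write $\KL$ for relative entropy and $\MI(X;Y)$ for mutual information. Conditioning on a function of $X$ does not increase $\MI(X;Y)$, and conditioning on an arbitrary variable $V$ changes it by at most $H(V)$. Suppose that $X$ is discrete, and let $U$ be the probability of the value taken by $X$ given $Y$, divided by its unconditional probability. Then $\EE\log U=\MI(X;Y)$ and $\EE(1/U)\le1$. The function $\ln u+1/u-1$ is nonnegative, and is at least $c\ln u$ for $u\ge\frac95$. Hence
\begin{equation}\label{eq:ratio}
 \EE\big[\log U;\ U\ge\tfrac95\big]\le C\,\MI(X;Y).
\end{equation}
The same holds conditionally.

The argument for the next lemma is that of Y.~Peres and B.~Solomyak \cite{PS2000}. It is essential for us that the bound holds at every scale.

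\begin{lemma}\label{lem:everyscale}
The limit $\alpha=\alpha(\mu)=\lim_{t\to\infty}H_t(\mu)/t$ exists, and
\[
 H_{t+L}(\mu)-H_t(\mu)\le\alpha L+C\qquad\text{for all }t,L\ge0.
\]
\end{lemma}
\begin{proof}
Denote the left-hand side by $e(t,L)$. Decomposing $\mu$ over $\Gamma(u)$ and using (E1) and (E2) gives $e(t+u,L)\ge e(t,L)-C$ for all $u\ge0$. Hence $H_{t+kL}(\mu)\ge k(e(t,L)-C)$, so that $e(t,L)\le L\liminf_uH_u(\mu)/u+C$. The case $t=0$, $L\to\infty$ shows that the limit exists.
\end{proof}

\begin{lemma}\label{lem:info}
Assume \textup{(A1)}. Let $\iii$ be a random word of length $n$, independent of $x$. Put $W=\varphi_\iii(x)$ and
\[
 \xi=\big(\Lambda_\iii|_Z,\ \QQ_{\log(1/r_\iii)}(\varphi_\iii(0))\big).
\]
Then $H(\xi)=\alpha\chi n+o(n)$ and $\MI(\iii;W\mid\xi)=o(n)$.
\end{lemma}
\begin{proof}
Let $\tau=\log(1/r_\iii)$. For large $t$, (E1) and Lemma \ref{lem:everyscale} give
\[
 \MI(\iii;\QQ_t(W))=\EE\big[H_t(\mu)-H_{t-\tau}(\mu)\big]+O(1)\le\alpha\chi n+C.
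\]
Therefore $\MI(\iii;W)\le\alpha\chi n+C$. Given $\xi$, the point $W$ lies in a ball of radius $C2^{-\tau}$, so
\[
 \MI(\xi;W)\ge H_{\chi n}(\mu)-C\,\EE|\chi n-\tau|-C=\alpha\chi n-o(n).
\]
Both claims follow, because $\MI(\iii;W)=\MI(\xi;W)+\MI(\iii;W\mid\xi)$ and $H(\xi\mid W)\le C\log n+C$.
\end{proof}

\section{Central translations}\label{sec:central}

Assume (A1), and let $N$ be an axis. The maps $\varphi_i$ induce similitudes of $\G/N$, with self-similar measure $\pi_N\mu$. In a bounded set the preimage of a ball of radius $r$ under $\pi_N$ is covered by $Cr^{-\dimh N}$ balls of radius $r$. Consequently,
\begin{equation}\label{eq:upper}
 \alpha(\mu)\le\dimh N+\alpha(\pi_N\mu).
\end{equation}

\begin{definition}
The measure $\mu$ is \emph{unsaturated} if (A1) holds and the inequality \eqref{eq:upper} is strict for every axis $N$.
\end{definition}

An unsaturated measure detects every central translation at its own scale. To state this, let
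\[
 \Delta_r(\nu,\nu')=\inf\EE\min\{1,d(Y,Y')/r\},
\]
where the infimum is over the couplings $(Y,Y')$ of $\nu$ and $\nu'$. This is a metric. It is convex, non-increasing in $r$ and invariant under central translations.

\begin{proposition}\label{prop:detect}
If $\mu$ is unsaturated, there is $c_0>0$ such that $\Delta_{\|z\|}(\mu,\mu z)\ge c_0$ for all $z\in Z\setminus\{0\}$.
\end{proposition}
\begin{proof}
Suppose that $\eps_n=\Delta_{t_n}(\mu,\mu z_n)\to0$, where $t_n=\|z_n\|$. By the triangle inequality, $\Delta_{t_n}(\mu,\mu(kz_n))\le k\eps_n$ for every $k\in\N$, where $kz_n$ is the $k$-fold sum. As $E$ is bounded and $\|kz\|\ge ck^{1/s}\|z\|$, this forces $t_n\to0$. Pass to a subsequence along which $\delta_{1/t_n}z_n\to u\ne0$. Let $e\in Z\cap V_j$ be the nonzero component of $u$ in the lowest layer, and let $N=\R e$.

Fix $k$ and put $R=k^{1/j}t_n$. For $0\le i<k$ the point $\delta_{1/R}(iz_n)$ converges, as $n\to\infty$, to a point within Euclidean distance $Ck^{-1/j}$ of $(i/k)e$. Let $\lambda_R$ be the uniform distribution on the segment from $0$ to $\delta_Re$. Taking first $k$ and then $n$ large, we find $R\le1$ for which $\Delta_R(\mu,\mu*\lambda_R)$ is as small as we please.

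Fix $L\ge1$ and choose such an $R=2^{-t}$ so that, in some coupling of $\mu$ and $\mu*\lambda_R$, the two points are within $2^{-t-L}$ of each other outside an event of probability $1/L$. Conditioning on this event or its complement, we see from (E1) and (E2) that $H_{t+L}-H_t$ has the same value for the two measures up to $O(1)$.

For $\iii\in\Gamma(t)$ let $\nu=\varphi_\iii\mu$. A ball of radius $r$ meets a coset of $N$ in a set of length at most $Cr^j$. Hence
\[
 (\nu*\lambda_R)(B(y,2^{-t-L}))\le C2^{-jL}\,\pi_N\nu\big(B(\pi_Ny,2^{-t-L})\big),
\]
and (E1) gives $H_{t+L}(\nu*\lambda_R)\ge jL+H_L(\pi_N\mu)-C$. By (E2) and Lemma \ref{lem:everyscale},
\[
 \alpha L+C\ge jL+H_L(\pi_N\mu).
\]
The constant does not depend on $L$. Thus $\alpha\ge j+\alpha(\pi_N\mu)$, a contradiction.
\end{proof}

Choose a basis of $Z$ adapted to the layers. Let $[z]$ be the maximum of $|z_k|^{1/j}$ over the coordinates $z_k$ of $z$, where $j$ is the layer of the coordinate. Then $[z-z']$ is a metric comparable to $d$. Let $\DD_\ell$ be the grid of boxes whose sides in the layer $j$ have length $2^{-j\ell}$, and let $\DD_\infty$ be the partition into points. We call $(a,a')$ an \emph{$\ell$-pair} if $2^{-\ell-1}<[a-a']\le2^{-\ell}$.

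Let $F$ be a random element of $Z$ with a finitely supported law $\theta$. We define $v_\ell=v_\ell(F)\in[0,1]$ as the largest total mass of a measure on $\ell$-pairs for which the average of the two marginals is at most $\theta$. In other words, with probability $v_\ell$ the value of $F$ can be produced by tossing a fair coin between the points of an $\ell$-pair. Write $\psi(v)=v\log(4/v)$. This function is increasing and concave on $[0,1]$.

\begin{lemma}\label{lem:pairs}
Let $L\in\N\cup\{\infty\}$ and let $F$ be independent of $x$. Then
\begin{enumerate}
\item[(i)] $H(\DD_L(F)\mid\DD_0(F))\le C+C\sum_{0\le\ell<L}\psi(v_\ell)$;
\item[(ii)] $\sum_{\ell\ge0}v_\ell\le C+CH(F)$;
\item[(iii)] if $\mu$ is unsaturated, $\sum_{0\le\ell<L}v_\ell\le C+C\,\MI\big(F;\QQ_L(xF)\mid\DD_0(F)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $B_\ell(a)=\{a':[a-a']\le2^{-\ell}\}$ and $u_\ell=\theta(B_\ell(F))/\theta(B_{\ell+1}(F))$. By (E1), applied in $Z$, the left-hand side is at most $C+\sum_{\ell<L}\EE\log u_\ell$. By \eqref{eq:doubling}, $\EE u_\ell\le C$.

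Give each $\ell$-pair $(a,a')$ the mass $\theta(a)\theta(a')/\theta(B_\ell(a))$. The total mass is $v=\EE(1-1/u_\ell)$. The first marginal is at most $\theta$. The second is at most $C\theta$, because $B_\ell(a')$ is a union of $C$ sets of diameter at most $2^{-\ell}$. Hence $v\le Cv_\ell$. If $v>0$, put $T=4/v$. We have $\log u\le2(1-1/u)\log T$ for $1\le u\le T$, and $\log u\le(u/T)\log T$ for $u>T$. Therefore $\EE\log u_\ell\le C\psi(v)\le C\psi(v_\ell)$.

(iii) Translate all the grids by one uniformly random vector of the unit box. This changes the right-hand side by $O(1)$. Let $A$ be a large integer and $A\le\ell\le L-A$. Put $Y=\QQ_L(xF)$, and let $\rho_D$ be the law of $Y$ given $F\in D$.

Suppose that the points of an $\ell$-pair lie in the boxes $D,D'\in\DD_{\ell+A}$. The total variation distance of $\rho_D$ and $\rho_{D'}$ is at least $c_0/2$. Indeed, otherwise $\Delta_{\|a-a'\|}(\mu a,\mu a')\le c_0/2+C2^{-A}$, contrary to Proposition \ref{prop:detect}. With probability at least $\frac12$ over the translation, both boxes lie in the same $P\in\DD_{\ell-A}$, and then Pinsker's inequality gives $\KL(\rho_D\|\rho_P)+\KL(\rho_{D'}\|\rho_P)\ge c$. Since
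\[
 \MI\big(\DD_{\ell+A}(F);Y\mid\DD_{\ell-A}(F)\big)=\int\KL\big(\rho_{\DD_{\ell+A}(a)}\,\|\,\rho_{\DD_{\ell-A}(a)}\big)\,d\theta(a),
\]
the average of this information over the translation is at least $cv_\ell$. By the chain rule, the sum of these informations over $\ell$ is at most $2A\,\MI(F;Y\mid\DD_0(F))$. The omitted values of $\ell$ contribute at most $2A$.

(ii) Repeat the last argument with $Y=F$. Now $\rho_D$ and $\rho_{D'}$ are mutually singular, and no assumption on $\mu$ is needed.
\end{proof}

In general the factor $\log(4/v_\ell)$ in (i) cannot be removed, as the uniform distribution on $\{2^{-1},\dots,2^{-k}\}\subset\R$ shows. For sums of independent variables it does no harm.

\begin{proposition}\label{prop:sums}
Let $\mu$ be unsaturated. Let $F=F_1+\dots+F_k$, where the $F_j\in Z$ are independent of each other and of $x$, and each takes at most $M$ values. Then for every $K\ge2$,
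\[
 H(F\mid\DD_0(F))\le C\big(1+\MI(F;xF\mid\DD_0(F))\big)\log K+CMk/\sqrt K.
\]
\end{proposition}
\begin{proof}
Let $S$ be the sum of $2^{i+1}$ independent copies of $F$. The copies of $F_j$ add up to a variable with at most $(2^{i+1}+1)^M$ values, so $H(S)\le Mk(i+2)$. A fair coin in one summand is a fair coin in the sum, whence $v_\ell(S)\ge1-(1-v_\ell(F))^{2^{i+1}}$. This is at least $\frac12$ when $v_\ell(F)\ge2^{-i-1}$. By Lemma \ref{lem:pairs}(ii), there are at most $CMk(i+2)$ such levels $\ell\ge0$. Consequently,
\[
 \sum_{\ell:\,v_\ell<1/K}\psi(v_\ell)\le CMk\sum_{i:\,2^{i+1}>K}(i+2)^22^{-i}\le CMk/\sqrt K.
\]
On the other levels $\psi(v_\ell)\le v_\ell\log(4K)$. Now apply parts (i) and (iii) of Lemma \ref{lem:pairs} with $L=\infty$.
\end{proof}

We also need a version of entropy growth under convolution in which the exceptional probability is exponentially small.

\begin{proposition}\label{prop:escape}
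\textup{(i)} Let $\mu$ be any self-similar measure and let $\eps>0$. There is $\eta>0$ such that, for large $m$, every union $S$ of at most $2^{(\alpha-\eps)m}$ balls of radius $2^{-m}$ satisfies $\mu(S)\le2^{-\eta m}$.

\textup{(ii)} Let $\mu$ be unsaturated and let $\kappa,A>0$. There is $\eta>0$ such that the following holds for large $m$. Suppose that $F\in Z\cap B(0,A)$ is independent of $x$, takes finitely many values, and lies in any given ball of radius $2^{-m}$ with probability at most $2^{-\kappa m}$. Then every union $S$ of at most $2^{(\alpha+\eta)m}$ balls of radius $2^{-m}$ satisfies $\PP(xF\in S)\le2^{-\eta m}$.
\end{proposition}
\begin{proof}
We prove (ii) first. Suppose that the event $xF\in S$ has probability greater than $2^{-\eta m}$, and let $\PP'$ be $\PP$ conditioned on it. Primes will refer to $\PP'$. We have $\KL(\PP'\|\PP)\le\eta m$ and
\begin{equation}\label{eq:small}
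 H'_m(xF)\le(\alpha+\eta)m+C.
\end{equation}

Fix a large integer $L$ and let $k=\lfloor m/L\rfloor$. Let $\iii_i\in\Gamma(iL)$ be the prefix of the word coding $x$, and let $D_i=\DD_{iL}(F)$. For $0\le i<k$ we define three numbers, using laws conditioned on $(\iii_i,D_i)$. Let $e_i$ be the entropy of the $\PP'$-law of $D_{i+1}$, and let $b_i$ be the relative entropy of this law with respect to the $\PP$-law. Let $a_i$ be the relative entropy of the $\PP'$-law of $(\iii_{i+1},D_{i+1})$ with respect to the product of the $\PP$-law of $\iii_{i+1}$ and the $\PP'$-law of $D_{i+1}$. Finally, let $b$ be the relative entropy of the two laws of $D_0$. The chain rule gives
\begin{gather*}
 b+\sum_i\EE'(a_i+b_i)\le\eta m,\\
 \kappa m-CL\le\EE'\big[-\log\PP(F\in D)|_{D=D_k}\big]\le C+b+\sum_i\EE'(e_i+b_i).
\end{gather*}
Hence
\begin{equation}\label{eq:budget}
 \sum_i\EE'a_i\le\eta m,\qquad\sum_i\EE'e_i\ge(\kappa-\eta)m-CL.
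\end{equation}

The pair $(\iii_i,D_i)$ determines $xF$ up to an error $C2^{-iL}$. By (E2),
\[
 H'_m(xF)\ge\sum_i\big(H'_{(i+1)L}(xF\mid\iii_i,D_i)-C\big).
\]
Fix a value of $(\iii_i,D_i)$. At most $2^{CL}$ cubes of $\QQ_{(i+1)L}$ are involved. By Pinsker's inequality and (E1), replacing the law of $(\iii_{i+1},D_{i+1})$ by the product law above changes the entropy in question by at most $CL\sqrt{a_i}+C$. After rescaling by $\varphi_{\iii_i}^{-1}$ and a central translation, the new entropy is $H_L(\tilde x\tilde F)+O(1)$. Here $\tilde x$ has law $\mu$, and $\tilde F\in Z$ is bounded, independent of $\tilde x$, and satisfies $H(\DD_L(\tilde F))=e_i+O(1)$. Moreover,
\[
 H_L(\tilde x\tilde F)=H_L(\mu)+\MI(\tilde F;\QQ_L(\tilde x\tilde F))+O(1).
\]
For $0<\eps_1<1$ we have $\psi(v)\le C(\eps_1+v/\eps_1)$. Parts (i) and (iii) of Lemma \ref{lem:pairs} therefore show that the last information is at least $c\eps_1e_i-C\eps_1^2L-C$. Summing over $i$, and using \eqref{eq:budget} and the Cauchy--Schwarz inequality, we get
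\[
 H'_m(xF)\ge k(H_L(\mu)-C)-Cm\sqrt{\eta L}+c\eps_1\big((\kappa-\eta)m-CL\big)-C\eps_1^2m.
\]
Choose $\eps_1$ small, then $L$ large, and then $\eta$ small. For large $m$ this contradicts \eqref{eq:small}.

For (i), take $F=0$ and omit the information term. The same argument gives $(\alpha-\eps)m+C\ge k(H_L(\mu)-C)-Cm\sqrt{\eta L}$, which is false for large $L$, small $\eta$ and large $m$.
\end{proof}

\begin{corollary}\label{cor:dim}
For every self-similar measure, the lower local dimension equals $\alpha(\mu)$ almost everywhere.
\end{corollary}
\begin{proof}
At most $2^{(\alpha-\eps)m}$ cubes of $\QQ_m$ have measure at least $2^{-(\alpha-\eps)m}$. Proposition \ref{prop:escape}(i), \eqref{eq:doubling} and the Borel--Cantelli lemma show that the lower local dimension is at least $\alpha$ almost everywhere. By (E1) and Fatou's lemma, its integral is at most $\alpha$.
\end{proof}

Thus every Borel set of positive measure has Hausdorff dimension at least $\alpha$, and some set of full measure has dimension $\alpha$. We denote this number by $\dim\mu$.

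\section{Overlaps modulo the centre}\label{sec:noncentral}

Throughout this section we assume (A1) and (A2). Fix a closed ball $B$ centred at $0$ with $\varphi_i(B)\subset B$ for all $i$. Let $\mathcal G$ be the group of similitudes of ratio $1$ whose linear part is the identity on $Z$. Its elements commute with the translations $T_z$. Put
\[
 \roo(g,g')=\sup_{y\in B}d(g(y),g'(y)),\qquad\bar\roo(g,g')=\min_{z\in Z}\roo(g,g'T_z).
\]
Then $\bar\roo$ is a left invariant metric on the classes $\bar g$. For $\gamma\in\mathcal G$ we call $u_\gamma(y)=y^{-1}\gamma(y)$ the \emph{displacement} of $\gamma$. Its coordinates belong to $\mathcal P$.

\begin{lemma}\label{lem:displacement}
The metric $\bar\roo$ is doubling. If $\bar\roo(\gamma,\id)\le R\le1$, then there are $z\in Z$ and a map $\zeta\colon\G\to Z$, with coordinates in $\mathcal P$ and $|\zeta|\le C$ on $B$, such that
\begin{gather}
 d\big(\gamma(y),\ y\cdot\delta_R\zeta(y)\cdot z\big)\le CR^{1+1/s}\qquad\text{for }y\in B,\label{eq:almostcentral}\\
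 R+\osc_B\zeta\ge c\,\big(\bar\roo(\gamma,\id)/R\big)^s.\label{eq:osc}
\end{gather}
Here $\osc_B\zeta$ is the Euclidean diameter of $\zeta(B)$.
\end{lemma}
\begin{proof}
Let $R>0$ and $\bar\roo(\gamma,\id)\le R$. After composing $\gamma$ with a central translation, which accounts for $z$, we have $\roo(\gamma,\id)\le R$. The polynomial map $w=\delta_{1/R}u_\gamma$ is then bounded on $B$, so it lies in a fixed bounded subset of a finite-dimensional space. If two such maps differ by at most $\eps$ on $B$, the corresponding isometries are within $CR\eps^{1/s}$ of each other, by \eqref{eq:compare}. This gives the doubling property.

Now let $R\le1$, and let $\Theta$ be the linear part of $\gamma$. From $u_\gamma(yv)=v^{-1}u_\gamma(y)\,\Theta v$ we obtain
\[
 \Theta v=w(y)^{-1}\cdot v\cdot w(y\,\delta_Rv).
\]
For $y\in B$ and $|v|\le1$ we have $|w(y\,\delta_Rv)-w(y)|\le CR$. Hence the linear maps $\Theta$ and $\Ad(w(y)^{-1})$ differ by at most $CR$. The first preserves the layers, while $\Ad(w(y)^{-1})-\id$ maps each layer into the higher ones. So the norm of $\Ad(w(y)^{-1})-\id$ is at most $CR$. Taking its logarithm, we see that $\operatorname{ad}w(y)$ has norm at most $CR$, that is, $w(y)$ is within Euclidean distance $CR$ of $Z$.

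Let $\zeta$ be the orthogonal projection of $w$ to $Z$. Then \eqref{eq:almostcentral} follows from \eqref{eq:compare}. Comparing $\gamma$ with the translation by $\delta_R\zeta(0)$ gives $\bar\roo(\gamma,\id)\le CR(R+\osc_B\zeta)^{1/s}$, which is \eqref{eq:osc}.
\end{proof}

We have no lower bound for the distances between compositions. However, they occupy only a few scales.

\begin{lemma}\label{lem:scales}
Let $n\ge2$. The positive numbers $\bar\roo(\varphi_\jjj^{-1}\varphi_\iii,\id)$, where $\iii,\jjj\in I^n$ and $\varphi_\jjj^{-1}\varphi_\iii\in\mathcal G$, lie in at most $n^C$ dyadic intervals $(2^{-k-1},2^{-k}]$.
\end{lemma}
\begin{proof}
By the triangle inequality,
\[
 \bar\roo(\gamma,\id)\asymp\min_{z\in Z}\|u_\gamma(0)z\|+\sup_{y\in B}\|u_\gamma(0)^{-1}u_\gamma(y)\|.
\]
This is comparable to the largest of finitely many numbers $|f(\gamma)|^{1/j}$, $1\le j\le s$. Here $f(\gamma)$ is a non-central coordinate of $u_\gamma(0)$ or a coefficient of the polynomial map $u_\gamma(0)^{-1}u_\gamma$. Each $f$ is a fixed polynomial in the entries of the matrix by which $\gamma$ acts on $\mathcal P$. For $\gamma=\varphi_\jjj^{-1}\varphi_\iii$ this matrix is a product of $2n$ matrices from a fixed finite set. Thus $f(\gamma)$ is a combination, with integer coefficients of size at most $C^n$, of the monomials of degree at most $Cn$ in a fixed finite list of real numbers. There are at most $n^C$ such monomials.

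Suppose that we have $k$ nonzero values of $f$, each at most half the previous one in absolute value. Their $2^k$ subset sums are distinct, so $2^k\le(2kC^n+1)^{n^C}$. Hence $k$ is bounded by a power of $n$.
\end{proof}

We come to the main estimate. It says that the image of a single random point carries a fixed proportion of the entropy of a random isometry modulo the centre, no matter how the central part is distributed.

\begin{proposition}\label{prop:noncentral}
Let $\mu$ be unsaturated and fix $A>0$. Let $g$ be a random element of $\mathcal G$ which is independent of $x$, takes finitely many values and satisfies $\|g(0)\|\le A$. Suppose that the positive $\bar\roo$-distances between its values lie in $J$ dyadic intervals. Then for all integers $m\ge m_0$,
\[
 H(\bar g)\le C\big(\MI(g;g(x))+m+J2^{-cm}\big).
\]
The constants $m_0$, $c$ and $C$ do not depend on $g$ or $J$.
\end{proposition}
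\begin{proof}
Put $m'=3sm$ and $R_i=2^{-im}$. Let $M$ be the least integer such that all words of length $M$ have ratio at most $2^{-sm'}$. Then $M\le Cm$. Let $\jjj$ consist of the first $M$ letters of the word coding $x$, and write $x=\varphi_\jjj(x')$. Thus $g$, $\jjj$ and $x'$ are independent, and $x'$ has law $\mu$. With $W=g(x)$ we have
\begin{equation}\label{eq:prefix}
 \MI(g;W\mid\jjj)\le\MI(g;W)+Cm.
\end{equation}
Fix $i_0\le C$ such that $R_{i_0}\le r_\jjj$ for all values of $\jjj$. In particular, $R_{i_0}\le2^{-sm'}$.

\emph{Step 1: a tree of partitions.}
We construct nested partitions $\TT_i$, $i\ge i_0$, of the values of $\bar g$ into cells of diameter at most $R_i$. By Lemma \ref{lem:displacement} we can take $\TT_{i_0}$ with at most $2^{Cm}$ cells. Call $i$ \emph{active} if the distance of some two values lies in $(R_{i+2},R_i]$. There are at most $3J$ active indices. If $i$ is not active, let $\TT_{i+1}=\TT_i$.

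If $i$ is active, choose in each cell of $\TT_i$ a maximal $R_{i+1}/4$-separated set, order it, and assign every point of the cell to the first centre within distance $t$. This divides the cell into at most $2^{Cm}$ \emph{children}. If $t$ is uniformly distributed in $[R_{i+1}/4,R_{i+1}/2]$, a given point is within $R_{i+2}$ of another child with probability at most $C2^{-m}$, by the doubling property. We can therefore choose $t$ in each cell so that
\begin{equation}\label{eq:padded}
 \PP(\bar g\text{ is within }R_{i+2}\text{ of a different child of its cell})\le C2^{-m}.
\end{equation}
We now have
\begin{equation}\label{eq:tree}
 H(\bar g)\le Cm+\sum_{i\text{ active}}H(\TT_{i+1}\mid\TT_i).
\end{equation}

Fix an active $i$ until the last paragraph of the proof. Write
\[
 R=R_i,\qquad Q=\QQ_{im}(W),\qquad Q'=\QQ_{im+m'}(W).
\]
Let $P\in\TT_i$ be the cell of $\bar g$, and let $\theta$ be the conditional law of $g$ given $P$. The atoms $g'$ of $\theta$ are called \emph{candidates}. A candidate is \emph{far} if $\bar\roo(g,g')>R_{i+2}$. Put $\nu_{g'}=g'\varphi_\jjj\mu$ and $\rho=\sum_{g'}\theta(g')\nu_{g'}$. The conditional law of $g$ given $P$, $\jjj$ and $Q$ is
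\[
 \theta_Q(g')=\theta(g')\nu_{g'}(Q)/\rho(Q),
\]
and $\theta_{Q'}$ is defined in the same way. Finally, let
\[
 a_i=\MI(g;Q'\mid Q,P,\jjj)=\EE\,\KL(\theta_{Q'}\|\theta_Q).
\]

\emph{Step 2: a far candidate rarely fits the observation.}
For each pair $g,g'$ in the same cell, fix $z$ and $\zeta$ as in Lemma \ref{lem:displacement} for $\gamma=g'^{-1}g$. Let $\Lambda=\Lambda_\jjj|_Z$ and $R'=R/r_\jjj\le1$. Let $\kkk\in\Gamma(\log(1/R'))$ be the prefix of the word coding $x'$, and write $x'=\varphi_\kkk(x'')$. The point $X=(g'\varphi_\jjj)^{-1}(W)$ equals $\varphi_\jjj^{-1}\gamma(x)$. We have $R\le2^{-sm'}$ and $|\zeta(x)-\zeta(\varphi_\jjj(0))|\le C2^{-sm'}$. Hence \eqref{eq:almostcentral} and \eqref{eq:compare} give
\begin{equation}\label{eq:X}
 d\big(X,\ \varphi_\kkk(x''F_\jjj)\cdot\Lambda^{-1}z\big)\le CR'2^{-m'},
\end{equation}
where
\[
 F_\jjj=\Lambda_\kkk^{-1}\Lambda^{-1}\delta_R\,\zeta(\varphi_\jjj(0))\in Z.
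\]
Up to signs on the layers, $\Lambda_\kkk^{-1}\Lambda^{-1}\delta_R$ is a dilation of $Z$ with ratio comparable to $1$. In particular, $\|F_\jjj\|\le C$, and $X$ lies within $CR'$ of the point $y_0=\varphi_\kkk(0)\cdot\Lambda^{-1}z$. Put $\beta(g')=\mu(B(y_0,C_1R'))$ with a large constant $C_1$. Then, for some constant $C_2$,
\begin{equation}\label{eq:beta}
 \nu_{g'}(Q)\le\beta(g')\le\nu_{g'}(B(W,C_2R)).
\end{equation}
The point of this definition is that $\beta(g')$ depends only on $g$, $g'$, $\Lambda$ and $\kkk$.

Fix $g$, a far candidate $g'$, a possible value of $\Lambda$, and $\kkk$. With these data frozen, the formula for $F_\jjj$ makes sense for all $\jjj\in I^M$, and $\jjj$ and $x''$ are independent with their original laws. By \eqref{eq:osc}, $\osc_B\zeta\ge c2^{-2sm}$. Apply Lemma \ref{lem:decay} to a coordinate of $\zeta$ with this oscillation, minus an arbitrary constant. For large $m$ we find that $F_\jjj$ lies in any given ball of radius $2^{-m'}$ with probability at most
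\[
 \sup_{z'\in Z}\mu\{|\zeta-z'|\le C2^{-m'}\}\le C\big(2^{2sm-m'}\big)^{\kappa_0}\le2^{-\kappa_0m'/4}.
\]
Let $\eta>0$ be given by Proposition \ref{prop:escape}(ii) for $\kappa=\kappa_0/4$ and the above bound on $\|F_\jjj\|$. It does not depend on the frozen data.

Call a candidate $g'$ \emph{heavy} if
\[
 \nu_{g'}(Q')>2^{-(\alpha+\eta/2)m'}\beta(g').
\]
In that case $X$ is the centre of a ball of radius $CR'2^{-m'}$ which is contained in $B(y_0,C_1R')$ and has $\mu$-measure greater than $2^{-(\alpha+\eta/2)m'}\beta(g')$. A disjoint family of such balls has at most $2^{(\alpha+\eta/2)m'}$ members. By \eqref{eq:X}, if $\Lambda_\jjj|_Z$ has the frozen value and $g'$ is heavy, then $x''F_\jjj$ belongs to a union of $C2^{(\alpha+\eta/2)m'}$ balls of radius $2^{-m'}$ which depends only on the frozen data. By Proposition \ref{prop:escape}(ii), this has probability at most $2^{-\eta m'}$.

Let $S$ be the set of candidates that are both far and heavy. We average the last estimate over the far $g'$ with weights proportional to $\theta(g')\beta(g')$, then over $\kkk$ and $g$, and sum over the at most $Cm^{\#I}$ values of $\Lambda$. The result is
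\begin{equation}\label{eq:rare}
 \EE\,\frac{\sum_{g'\in S}\theta(g')\beta(g')}{\sum_{g'}\theta(g')\beta(g')}\le Cm^{\#I}2^{-\eta m'}.
\end{equation}

\emph{Step 3: the observation identifies the child.}
Consider the following four conditions:
\begin{enumerate}
\item[(a)] the fraction in \eqref{eq:rare} is at most $2^{-\eta m'/2}$;
\item[(b)] $\rho(B(W,C_2R))\le2^{\eta m'/10}\rho(Q)$;
\item[(c)] $\KL(\theta_{Q'}\|\theta_Q)\le\eta m'/100$;
\item[(d)] $\theta_{Q'}(g)\le2^{\eta m'/10}\theta_Q(g)$.
\end{enumerate}
By \eqref{eq:rare}, \eqref{eq:doubling} and Markov's inequality, (a) and (b) fail with probability at most $2^{-cm}$. By Markov's inequality and \eqref{eq:ratio}, (c) and (d) fail with probability at most $Ca_i/m$. Let $\Omega$ be the event
\[
 \nu_g(Q')\ge2^{-(\alpha+\eta/10)m'}\nu_g(Q).
\]
Given $g$ and $\jjj$, the mean of the nonnegative variable $\log(\nu_g(Q)/\nu_g(Q'))$ is at most $\alpha m'+C$, by Lemma \ref{lem:everyscale} and (E1). Hence, for large $m$,
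\begin{equation}\label{eq:typical}
 \PP(\Omega\mid g)\ge c.
\end{equation}

Suppose that $\Omega$ and (a)--(d) hold. By \eqref{eq:beta} and (b),
\begin{equation}\label{eq:totalbeta}
 \sum_{g'}\theta(g')\beta(g')\le2^{\eta m'/10}\rho(Q).
\end{equation}
Together with (a) and \eqref{eq:beta} this gives $\theta_Q(S)\le2^{-2\eta m'/5}$. Since
\[
 \KL(\theta_{Q'}\|\theta_Q)\ge\theta_{Q'}(S)\log(1/\theta_Q(S))-1,
\]
condition (c) yields $\theta_{Q'}(S)<\frac1{20}$ for large $m$. On the other hand, (d) and $\Omega$ imply
\[
 \frac{\rho(Q')}{\rho(Q)}=\frac{\nu_g(Q')}{\nu_g(Q)}\cdot\frac{\theta_Q(g)}{\theta_{Q'}(g)}\ge2^{-(\alpha+\eta/5)m'}.
\]
By \eqref{eq:totalbeta}, the candidates that are not heavy therefore have $\theta_{Q'}$-measure at most $2^{-\eta m'/5}<\frac1{20}$. So the far candidates have $\theta_{Q'}$-measure less than $\frac1{10}$.

Let $p$ and $p'$ be the measures, with respect to $\theta$ and $\theta_{Q'}$, of the child containing $\bar g$. Taking \eqref{eq:padded} into account, we have proved
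\begin{equation}\label{eq:decode}
 \PP\big(\Omega\text{ and }p'<\tfrac9{10}\big)\le Ca_i/m+2^{-cm}.
\end{equation}

\emph{Step 4: entropy.}
We have $H(\TT_{i+1}\mid\TT_i)=\EE\log(1/p)$. A child with $p>\frac12$ contributes to the entropy of its cell at most a constant times the total measure of the other children. As $p$ is a function of $g$, it follows from \eqref{eq:typical} that
\[
 H(\TT_{i+1}\mid\TT_i)\le C\,\EE\big[\log\tfrac1p;\ p\le\tfrac12\big]\le C\,\EE\big[\log\tfrac1p;\ p\le\tfrac12,\ \Omega\big].
\]
Where $p\le\frac12$ and $p'\ge\frac9{10}$, we have $p'/p\ge\frac95$ and $\log(1/p)\le2\log(p'/p)$. By \eqref{eq:ratio}, this part of the expectation is at most $Cb_i$, where
\[
 b_i=\MI(\TT_{i+1};Q'\mid\TT_i,\jjj).
\]
A cell has at most $2^{Cm}$ children, so $\PP(p\le2^{-k})\le2^{Cm-k}$ for all $k$. Hence the remaining part is at most $Cm\,\PP(\Omega,\,p'<\frac9{10})+2^{-cm}$. Now \eqref{eq:decode} gives
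\[
 H(\TT_{i+1}\mid\TT_i)\le C(a_i+b_i+2^{-cm}).
\]

It remains to sum over the active indices. We have $b_i\le\MI(\TT_{i+1};W\mid\TT_i,\jjj)$, so the chain rule in the first variable gives $\sum_ib_i\le\MI(g;W\mid\jjj)$. Since $P$ is a function of $g$,
\[
 a_i\le\MI\big(g;\QQ_{(i+3s)m}(W)\mid\QQ_{im}(W),\jjj\big),
\]
and the chain rule in the second variable gives $\sum_ia_i\le3s\,\MI(g;W\mid\jjj)$. The claim follows from \eqref{eq:tree} and \eqref{eq:prefix}.
\end{proof}

\section{Dimension of self-similar sets and measures}\label{sec:dimension}

We can now show that an exact overlap and a saturated axis are the only reasons for a loss of dimension.

\begin{theorem}\label{thm:main}
Let $\mu$ be a self-similar measure in a nontrivial graded group, and assume \textup{(A1)} and \textup{(A2)}. Then $\dim\mu$ is the smallest of the numbers
\[
 h/\chi\qquad\text{and}\qquad\dimh N+\dim\pi_N\mu,\quad N\text{ an axis}.
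\]
\end{theorem}
\begin{proof}
By Corollary \ref{cor:dim} we may work with $\alpha$. Let $\iii$, $W$ and $\xi$ be as in Lemma \ref{lem:info}. Since $\xi$ is a function of $\varphi_\iii$, that lemma gives
\begin{equation}\label{eq:hidden}
 H(\varphi_\iii)=\alpha\chi n+H(\varphi_\iii\mid\xi)+o(n).
\end{equation}
In particular, $\alpha\le h/\chi$. In view of \eqref{eq:upper}, it remains to prove that $\alpha\ge h/\chi$ if $\mu$ is unsaturated. Assume this, and write $D_n=\MI(\iii;W\mid\xi)=o(n)$.

For each value of $\xi$ fix a word $\iii_0$ giving that value. Conditionally on $\xi$, the map $g=\varphi_{\iii_0}^{-1}\varphi_\iii$ belongs to $\mathcal G$ and satisfies $\|g(0)\|\le C$. The average over $\xi$ of $\MI(g;g(x))$ is $D_n$. Lemma \ref{lem:scales} and Proposition \ref{prop:noncentral}, with $m=\lfloor\sqrt n\rfloor$, give
\begin{equation}\label{eq:modcentre}
 H(\bar\varphi_\iii\mid\xi)\le C\big(D_n+m+n^C2^{-cm}\big)=o(n).
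\end{equation}

Let $n=kb$, and split $\iii$ into words $\iii_1,\dots,\iii_k$ of length $b$. Put $\Xi=(\bar\varphi_{\iii_1},\dots,\bar\varphi_{\iii_k})$. The entropy of the class of a random word is subadditive in the length. Hence
\[
 H(\Xi\mid\bar\varphi_\iii)=kH(\bar\varphi_{\iii_1})-H(\bar\varphi_\iii)\le\eps_bn,
\]
where $\eps_b\to0$ as $b\to\infty$. By \eqref{eq:modcentre}, $H(\Xi\mid\xi)\le\eps_bn+o(n)$.

Given $\Xi$, the words $\iii_j$ are still independent, and $\varphi_{\iii_j}=\Psi_jT_{z_j}$, where $\Psi_j$ is a fixed representative of the class and $z_j\in Z$ is a function of $\iii_j$. Moving the central translations to the right, we get
\[
 \varphi_\iii=\Psi_1\cdots\Psi_kT_F,\qquad F=F_1+\dots+F_k,
\]
where $F_j$ is a fixed linear image of $z_j$. Thus the $F_j$ are conditionally independent, and each takes at most $(\#I)^b$ values. Given $\Xi$, each of $\xi$ and $\DD_0(F)$ determines the other up to $C$ possibilities. As $\Xi$ and $F$ are functions of $\iii$, it follows that
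\[
 \MI(F;xF\mid\DD_0(F),\Xi)\le\MI(\iii;W\mid\DD_0(F),\Xi,\xi)+C\le D_n+C.
\]
Proposition \ref{prop:sums} now gives, for every $K\ge2$,
\begin{align*}
 H(\varphi_\iii\mid\xi)&\le H(\Xi\mid\xi)+H(F\mid\DD_0(F),\Xi)+C\\
 &\le\eps_bn+o(n)+C(1+D_n)\log K+C(\#I)^bn/\sqrt K.
\end{align*}
Insert this in \eqref{eq:hidden} and divide by $n$. Letting first $k$, then $K$ and finally $b$ tend to infinity yields $h\le\alpha\chi$.
\end{proof}

For systems without rotations the theorem can be iterated. If $N$ is a homogeneous normal subgroup, let $h_N$ be the entropy $h$ of the system induced on $\G/N$. Thus $h_{\{0\}}=h$ and $h_\G=0$.

\begin{theorem}\label{thm:formula}
Let $\varphi_i(y)=a_i\cdot\delta_{r_i}y$ be a system in a graded group $\G$, and assume \textup{(A2)}. Then every self-similar measure of the system satisfies
\[
 \dim\mu=\min_N\Big\{\dimh N+\frac{h_N}{\chi}\Big\},
\]
where $N$ runs over all homogeneous normal subgroups of $\G$. Without \textup{(A2)}, the formula holds with $\G$ replaced by the subgroup given by Lemma \ref{lem:zariski}.
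\end{theorem}
\begin{proof}
We use induction on the topological dimension of $\G$; the trivial group is clear. For an axis $N_0$, the system induced on $\G/N_0$ has the same form and satisfies (A2). Hence $\dimh N_0+\dim\pi_{N_0}\mu$ is the minimum of $\dimh N+h_N/\chi$ over the homogeneous normal subgroups $N\supset N_0$. A nontrivial normal subgroup of a nilpotent group meets the centre nontrivially, so every nontrivial homogeneous one contains an axis. The formula now follows from Theorem \ref{thm:main}. For the last claim, conjugate as in Lemma \ref{lem:zariski} and restrict the maps to the subgroup, where (A2) holds.
\end{proof}

Let $q(\G)$ be the smallest $j$ for which $Z\cap V_j\ne\{0\}$. The system has an \emph{exact overlap} if $\varphi_\iii=\varphi_\jjj$ for two different finite words.

\begin{theorem}\label{thm:sets}
Let $E$ be the invariant set, and $\sigma$ the similarity dimension, of a system of at least two contracting similitudes of a Carnot group $\G$. Suppose that there are no exact overlaps.
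\begin{enumerate}
\item[(i)] If \textup{(A1)} and \textup{(A2)} hold, then $\dimh E\ge\min\{\sigma,q(\G)\}$.
\item[(ii)] If the maps have the form $a_i\cdot\delta_{r_i}y$, then $\dimh E\ge\min\{\sigma,1\}$.
\end{enumerate}
Consequently, if $\sigma\le q(\G)$ in the setting of \textup{(i)}, or $\sigma\le1$ in the setting of \textup{(ii)}, then $\dimh E=\sigma$ if and only if there are no exact overlaps.
\end{theorem}
\begin{proof}
Take $p_i=r_i^\sigma$. In the absence of exact overlaps, $h=\sum_ip_i\log(1/p_i)=\sigma\chi$. Every axis has dimension at least $q(\G)$, so (i) follows from Theorem \ref{thm:main}. In (ii) the maps do not have a common fixed point, for otherwise they would commute. The subgroup of Lemma \ref{lem:zariski} is therefore nontrivial. A map of the given form is determined by its restriction to this subgroup, so Theorem \ref{thm:main} applies there with the same $h$.

The natural covers give $\dimh E\le\sigma$. If $\varphi_\iii=\varphi_\jjj$ with $\iii\ne\jjj$, then $\iii\jjj$ and $\jjj\iii$ are different words of the same length with the same map. Deleting one of them from the corresponding iterate of the system shows that $\dimh E<\sigma$.
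\end{proof}

Combined with \cite[Theorem 4.9]{RV2011}, this describes all cases in the stated range of $\sigma$. Under the open set condition, $0<\HH^\sigma(E)<\infty$. With an exact overlap, $\dimh E<\sigma$. In every other case $\dimh E=\sigma$ and $\HH^\sigma(E)=0$.

\subsection{The Heisenberg groups}

The centre of $\Hei^n=\R^{2n}\times\R$ is the second layer. It is the only axis, so (A1) holds for all similitudes. Let $\pi\colon\Hei^n\to\R^{2n}$ be the projection. Theorems \ref{thm:main} and \ref{thm:sets} take the following form.

\begin{corollary}\label{cor:heis}
Consider an arbitrary system of contracting similitudes of $\Hei^n$ for which $\pi(E)$ lies in no affine hyperplane. Each of its self-similar measures satisfies
\[
 \dim\mu=\min\{h/\chi,\ 2+\dim\pi\mu\}.
\]
If $\sigma\le2$, then $\dimh E=\sigma$ if and only if there are no exact overlaps.
\end{corollary}

In particular, a lift can lose dimension without exact overlaps only if the Euclidean system below it has already lost dimension. More precisely, if $\dim\pi\mu$ has its largest possible value $\min\{2n,\chi^{-1}\sum_ip_i\log(1/p_i)\}$, then $\dim\mu=\min\{2n+2,h/\chi\}$. For translations and dilations of $\Hei^1$, Theorem \ref{thm:formula} reads
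\[
 \dim\mu=\min\Big\{\frac h\chi,\ 2+\frac{h_Z}\chi,\ 3+\inf_N\frac{h_N}\chi,\ 4\Big\},
\]
where $N$ runs over the vertical planes through the origin.

\begin{example}
The bound $\sigma\le2$ cannot be improved. Write the group law of $\Hei^1$ as $(v,t)(v',t')=(v+v',t+t'+\frac12\det(v,v'))$. Let $r<\frac12$ be rational, let $K\in\N$, and put
\[
 \varphi_i(y)=(v_i,t_i)\cdot\delta_ry,\qquad i=1,\dots,3K.
\]
Here each of $(0,0)$, $(1,0)$ and $(0,1)$ occurs $K$ times among the $v_i$, and $1,t_1,\dots,t_{3K}$ are linearly independent over the rationals. The last coordinate of $\varphi_\iii(0)$ differs from $\sum_kr^{2(k-1)}t_{i_k}$ by a rational number. It therefore determines $\iii$, and there are no exact overlaps. We have $\sigma=\log(3K)/\log(1/r)$.

The set $\pi(E)$ is a strongly separated planar self-similar set of dimension $\sigma_0=\log3/\log(1/r)$. The covering argument behind \eqref{eq:upper} gives $\dimh E\le2+\sigma_0$. Corollary \ref{cor:heis}, applied with equal probabilities, then shows that
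\[
 \dimh E=\min\{\sigma,2+\sigma_0\}.
\]
Thus the dimension drops precisely when $K>r^{-2}$. Taking $K=\lfloor r^{-2}\rfloor+1$ and $r$ small, we get a drop with $\sigma$ arbitrarily close to $2$.
\end{example}

\begin{remarks}
(i) Only normal subgroups appear in \eqref{eq:intro}, and this is where (A2) matters. A system without exact overlaps which is confined to a horizontal line of $\Hei^1$ has dimension at most $1$, however large $\sigma$ is. Suppose that we add maps of arbitrarily small probability so that (A2) holds and no exact overlaps are created. By Corollary \ref{cor:heis}, the dimension of the measure then jumps to $h/\chi$, as long as $h/\chi\le2$.

(ii) Systems that violate (A1) are not covered by our results. Examples are general rotations of $\R^d$ and of the quaternionic Heisenberg groups. The condition is used to pass to the quotient by an axis and to bound the number of the maps $\Lambda_\iii|_Z$.
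\end{remarks}

\end{document}
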